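\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\H{{\mathbb H}}
\def\Z{{\mathbb Z}}
\def\B{{\mathfrak B}}
\def\m{{\mathfrak m}}
\def\Rc{\mathring R}
\def\la{\langle}
\def\ra{\rangle}
\def\e{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}

\title{Universal bounds for Einstein Dehn filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the higher-dimensional Dehn filling theorem of Anderson and
Bamler holds with constants depending only on the dimension. This yields a
universal bound on the number of slopes per cusp that must be excluded in
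order to obtain an Einstein metric, and a uniform asymptotic formula for the
loss of volume. The proof deforms an explicit model metric to an Einstein
metric, and controls the deformation by a Weitzenb\"ock formula whose weight
is adapted to the horoball packing.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $X$ be a complete, non-compact hyperbolic $n$-manifold of finite volume
whose cusp cross-sections $T_i$ are tori. A {\em slope} on $T_i$ is a
primitive element $\gamma_i$ of $\pi_1T_i$, up to sign. Attaching a copy of
$D^2\times T^{n-2}$ to each $T_i$ so that $\gamma_i$ bounds a disk produces a
closed manifold $X(\gamma)$. When $n=3$, Thurston \cite{Th} showed that
$X(\gamma)$ is hyperbolic once finitely many slopes on each cusp are excluded.
When $n\ge4$ the long fillings contain $\Z^{n-2}$ in their fundamental groups,
so they are not hyperbolic. Nevertheless, Anderson \cite{An} and Bamler
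\cite{Ba} proved that they carry Einstein metrics. The meaning of ``long'' in
that theorem depends on the volume of $X$, and so does the number of excluded
slopes. To our knowledge it has been open whether this dependence is necessary.

We show here that it is not. In every dimension $n\ge4$, the number of slopes
that must be excluded from a cusp is bounded in terms of $n$ alone,
regardless of the volume of $X$ and of the number of its cusps.

The model for this statement is the theorem of Hodgson and Kerckhoff
\cite{HK1} that a one-cusped hyperbolic $3$-manifold has at most $60$
non-hyperbolic fillings. They deform the complete structure through
cone-manifolds, write the infinitesimal deformation as an explicit model plus a
correction term, and use a Weitzenb\"ock formula and a packing argument to
obtain estimates in which the manifold does not appear. We follow the same
plan. In dimension $3$ the method has been developed in \cite{HK2} and
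\cite{FPS}, under a bound on a sum over all the cusps. Hamenst\"adt and
J\"ackel \cite{HJ} gave an approach through the Einstein equation, based on
integral estimates with exponential weights, which allows arbitrarily many
cusps provided that they are sparsely distributed. In higher dimensions, Fine
and Premoselli \cite{FP} used Koiso's Weitzenb\"ock formula to construct Einstein
metrics on branched covers of large volume. There the error of the model metric
has to be small in $L^2$.

The criterion of \cite{HK1} is that the {\em normalized length}
$\hat L_i={\rm length}(\gamma_i)/\vol(T_i)^{1/(n-1)}$ be large. For $n\ge4$
this would not bound the number of excluded slopes, since a flat torus of
volume $1$ and dimension at least $3$ can have arbitrarily many short slopes.
We use instead the {\em relative length}
$$\ell_i=\frac{{\rm length}(\gamma_i)}{\sys(T_i)},\qquad \ell=\min_i\ell_i,$$
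where $\sys(T_i)$ is the length of the shortest closed geodesic in the flat
torus $T_i$. By Minkowski's theorem $\ell_i\ge c(n)\hat L_i$, so a slope with
large normalized length also has large relative length.

The argument runs as follows. As in \cite{An} and \cite{Ba}, we replace each
cusp by a toral black hole. This gives a metric $g$ on $X(\gamma)$ which is
Einstein up to an error of size $\ell^{1-n}$. We look for a correction term $h$
solving a gauge-fixed Einstein equation $\Phi(h)=0$, and we reach it along the
path of equations $\Phi(h)=(1-t)\Phi(0)$.

The difficulty is that the error is small only pointwise. Its $L^2$ norm can be
arbitrarily large, and the Green's function of the linearized equation on
$\H^n$ decays exactly as fast as the volume of spheres grows. The contributions
of the horoballs at a given point therefore do not converge absolutely. Behind
this is a family of bounded solutions, the {\em affine deformations}, which
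change the flat metric on a family of parallel horospheres by a constant.

We apply the Weitzenb\"ock formula on $\H^n$ with a weight that decays at this
critical rate. What it then controls is the failure of $h$ to look like an affine
deformation, as seen from the base point. Near the place where a ray from the
base point enters a horoball, an affine deformation is incompatible with
invariance under the shortest parabolic element. So every horoball contributes
positive energy, and this energy pays for making the weight decay a little
faster each time a ray enters a horoball. With the new weight the sum over all
horoballs converges, and has a universal bound. The nonlinear terms, which are
present everywhere and do not decay, are controlled by the same energy because
affine deformations solve the full equation.

Several ingredients have a history. The exponential decay of the energy in the
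Hodgson--Kerckhoff formula was found by Brock and Bromberg \cite{BB}. The
principle that short loops obstruct affine deformations goes back to McMullen
\cite{Mc}. The weights are of Agmon's type \cite{Ag}, and our energy resembles
the Carleson norms of Koch and Lamm \cite{KL}. The special role of affine
deformations in Dehn filling is central to \cite{An} and \cite{Ba}.

In the following statements $n\ge4$, all constants depend only on $n$, and
$\|h\|$ is the $C^{2,1/2}$ norm. The metric $g$ and the operator $\Phi$ are
defined in Section \ref{model}. Most of the paper is devoted to the first
theorem.

\begin{theorem}\label{apriori}
There are positive constants $\delta$, $\ell_*$ and $C$ with the following
property. If $\ell\ge\ell_*$, $\|h\|\le\delta$ and $\Phi(h)=(1-t)\Phi(0)$ for
some $t\in[0,1]$, then $\|h\|\le C\ell^{1-n}$.
\end{theorem}

This estimate does not produce any solutions. For that we need a uniform form
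of local rigidity.

\begin{theorem}\label{rigid}
There are positive constants $\delta$ and $\ell_*$ such that, if
$\ell\ge\ell_*$ and $\|h\|\le\delta$, then $d\Phi_h:C^{2,1/2}\to C^{0,1/2}$ is
an isomorphism. If in addition $\Phi(h)=0$, then $g+h$ is a smooth Einstein
metric with $\Ric=-(n-1)(g+h)$.
\end{theorem}

Choose $\delta$ and $\ell_*$ that work in both theorems, and take
$\ell\ge\ell_*$ so large that $C\ell^{1-n}\le\delta/2$. Consider the set of
$t\in[0,1]$ for which $\Phi(h)=(1-t)\Phi(0)$ has a solution with
$\|h\|\le\delta$. It contains $0$, and it is closed by the Arzel\`a--Ascoli
theorem. Any such solution has $\|h\|\le\delta/2$ by Theorem \ref{apriori}, so
the set is open by Theorem \ref{rigid} and the implicit function theorem. It
therefore contains $1$, and we obtain the main result.

\begin{theorem}\label{main}
For every $n\ge4$ there are constants $\ell_0$ and $C$ with the following
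property. Let $X$ be a complete hyperbolic $n$-manifold of finite volume with
torus cusps, and choose on each cusp a slope of relative length at least
$\ell_0$. Then $X(\gamma)$ carries an Einstein metric $g_E$ with
$\Ric=-(n-1)g_E$ and $\|g_E-g\|\le C\ell^{1-n}$.
\end{theorem}

In a lattice of rank $n-1$ and systole $1$, the open balls of radius $1/2$
about the lattice points are disjoint. So there are at most
$(2\ell_0+1)^{n-1}$ lattice points of length less than $\ell_0$.

\begin{corollary}\label{count}
Let $X$ be a complete hyperbolic $n$-manifold of finite volume with torus
cusps, $n\ge4$. After excluding at most $(2\ell_0+1)^{n-1}$ slopes from each
cusp, every Dehn filling of $X$ carries an Einstein metric.
\end{corollary}

Unlike the constants of \cite{HK1}, ours are not explicit, because
compactness is used at two points of the proof. On the other hand, the change in
volume can be computed to leading order with a uniform error (Theorem
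\ref{volume}).

Section \ref{model} constructs the model metric and proves Theorem \ref{rigid}.
Section \ref{weitz} derives the weighted inequality on $\H^n$. Section
\ref{pack} builds the weight from the horoball packing. Section \ref{control}
combines these to prove Theorem \ref{apriori}, and Section \ref{compare} treats
the volume.

\section{The model metric and local rigidity}\label{model}

From now on $N=n-1\ge3$ and $\e=\ell^{-N}$. The constants implied by $\lesssim$
and $O(\cdot)$ depend only on $n$.

By the Margulis lemma there is $\mu=\mu(n)\in(0,1]$ such that the
cross-sections $T_i$ with $\sys(T_i)=\mu$ bound disjoint embedded cusp
neighborhoods. In the $i$th cusp, write the hyperbolic metric as
$$g_0=u^{-2}du^2+u^2(d\theta^2+|dy|^2),\qquad
(\theta,y)\in(\R\times\R^{n-2})/\Lambda_i,$$
with coordinates chosen so that $\gamma_i$ is the translation
$\theta\mapsto\theta+\beta$, where $\beta=4\pi/N$. Then $T_i=\{u=U_i\}$ with
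$U_i=\mu\ell_i/\beta$, and the cusp is $\{0<u\le U_i\}$.

The {\em toral black hole} is $\B=\R^2\times\R^{n-2}$ with the metric
\begin{equation}\label{bh}
V^{-1}du^2+V\,d\theta^2+u^2|dy|^2,\qquad V=u^2(1-u^{-N}),
\end{equation}
where $u\ge1$ and $\theta$ is taken modulo $\beta$. It is smooth along $u=1$
because $V'(1)=4\pi/\beta$. Put $w=u^{-N}$. The curvature operator is diagonal
in the coordinate frame, with sectional curvatures
\begin{gather*}
K_{u\theta}=-1+\tfrac12(N-1)(N-2)w,\\
K_{uj}=K_{\theta j}=-1-\tfrac12(N-2)w,\qquad K_{jk}=-1+w,
\end{gather*}
where $j,k$ are $y$-directions. In particular $\B$ is Einstein with constant
$-N$.

The group $\Lambda_i/\la\gamma_i\ra$ acts freely on $\B$, and the quotient of
$\{u\le U_i\}$ is $D^2\times T^{n-2}$ with meridian $\gamma_i$. We call it the
$i$th {\em tube}. Fix a smooth function $\xi$ equal to $1$ on $(-\infty,1/2]$
and to $0$ on $[1,\infty)$. The {\em model metric} $g$ on $X(\gamma)$ is $g_0$
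outside the tubes. In the $i$th tube it is given by (\ref{bh}), with
$$V=u^2\bigl(1-\xi(u/U_i)\,u^{-N}\bigr).$$
Where $u\ge2$, the tensor $g-g_0$ and its derivatives are $O(u^{-N})$. The
tensor $\Ric_g+Ng$ is supported in the {\em shells} $U_i/2\le u\le U_i$, where
it and its derivatives are $O(U_i^{-N})$, hence $O(\e)$.

The curvature of $g$ and each of its derivatives are uniformly bounded. We
define H\"older norms by pulling back under the exponential map to balls of a
fixed radius. The interior Schauder estimates then hold with uniform constants.

For a symmetric $2$-tensor $h$, let $b_g(h)=-\dv_gh+\frac12d\tr_gh$. Following
Biquard \cite{Bi}, put
$$\Phi_g(h)=\Ric_{g+h}+N(g+h)+\delta^*_{g+h}\,b_g(h),$$
where $\delta^*$ is the symmetrized covariant derivative. We write
$\Phi=\Phi_g$ for the model metric, so that $\Phi(0)=\Ric_g+Ng$. Let
$$L=\nabla^*\nabla-2\Rc,$$
where $\Rc$ is the action of the curvature on symmetric tensors, normalized by
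$\Rc g=\Ric$. In curvature $-1$ we have $\Rc h=h-(\tr h)g_0$. The derivative of
$\Phi_g$ at $0$ is $\frac12L$ wherever $\Ric_g=-Ng$. In the shells it differs
from $\frac12L$ by a term of order zero and size $O(\e)$.

Regard $h$ as a $1$-form with values in the cotangent bundle, with exterior
covariant derivative $d^\nabla h$. For compactly supported $h$, Koiso's
Weitzenb\"ock formula (\cite{Ko}, \cite[Chapter 12]{Be}) reads
\begin{equation}\label{koiso}
\int\la Lh,h\ra=\int|d^\nabla h|^2+|\dv h|^2-\la\Ric\circ h,h\ra-\la\Rc h,h\ra.
\end{equation}
For $n=3$ this is the formula behind \cite{HK1}. For $n\ge5$ its curvature terms
are not positive near the core of a black hole, and we compensate with a Hardy
inequality. (For earlier work on the nondegeneracy of these metrics, see
\cite{ACD}.)

\begin{lemma}\label{gap}
For compactly supported $h$ on $\B$ we have
$\int\la Lh,h\ra\ge\frac2N\int|h|^2$. On $(X(\gamma),g)$ the same holds with
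$\frac1N$ in place of $\frac2N$, provided $\ell$ is sufficiently large.
\end{lemma}

\begin{proof}
On $\B$, the eigenvalues of $\Rc$ are the numbers $-K_{ab}$, the number $-N$ on
multiples of the metric, and
$$\lambda(w)=K_{u\theta}-2K_{uj}=1+\tfrac12(N+1)(N-2)w$$
on the trace-free tensor ${\rm diag}(N-1,N-1,-2,\dots,-2)$. The last is the
largest. So (\ref{koiso}) gives
\begin{equation}\label{first}
\int\la Lh,h\ra\ge\int(N-\lambda)|h|^2.
\end{equation}
For any vector field $Y$, expanding $\int|\nabla h-Y\otimes h|^2\ge0$ gives
$$\int|\nabla h|^2\ge-\int(\dv Y+|Y|^2)|h|^2.$$
Take $Y=\nabla\log w$. Since
$\Delta w=u^{1-N}(u^{N-1}Vw')'=-N^2w^2$, we have $\dv Y+|Y|^2=-N^2w$. Hence
\begin{equation}\label{second}
\int\la Lh,h\ra\ge\int(N^2w-2\lambda)|h|^2.
\end{equation}
Add $\frac2N$ times (\ref{first}) to $\frac{N-2}N$ times (\ref{second}). The
coefficient of $|h|^2$ is an affine function of $w\in[0,1]$, equal to $\frac2N$
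at $w=0$ and to $1$ at $w=1$. This proves the first claim.

On $X(\gamma)$, put $w=0$ outside the tubes. Replace $Y$ by $\zeta Y$, where
$0\le\zeta\le1$, $\zeta=1$ for $u\le\sqrt{U_i}$, $\zeta=0$ for $u\ge U_i/2$, and
$|\nabla\zeta|\lesssim1/\log U_i$. As $|Y|\le N$,
$$\dv(\zeta Y)+|\zeta Y|^2\le-N^2\zeta w+N|\nabla\zeta|.$$
So (\ref{first}) and (\ref{second}) hold with errors in the coefficients that
tend to zero uniformly as $\ell\to\infty$.
\end{proof}

\begin{corollary}\label{liouville}
If $Lh=0$ on $\B$ and $|h|^2\le Cu^{-N}\log(2u)$ for some $C$, then $h=0$.
\end{corollary}

\begin{proof}
By interior estimates, $\nabla h$ satisfies a bound of the same form. Let $d$ be
the distance from a point with $u=1$ and $y=0$, and let $\psi=e^{-d/\sqrt N}$.
Since $d\ge\max(\log u,|y|)$ and the volume form is
$u^{N-1}du\,d\theta\,dy$, the tensor $\psi h$ lies in $H^1$. Integration by
parts and Lemma \ref{gap} give
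$$0=\int\psi^2\la Lh,h\ra\ge\frac2N\int\psi^2|h|^2-\int|\nabla\psi|^2|h|^2
\ge\frac1N\int\psi^2|h|^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
The curvature of $g$ is bounded, so Lemma \ref{gap} implies
$\int\la Lv,v\ra\ge c\|v\|_{H^1}^2$ with $c=c(n)>0$. The coefficients of
$d\Phi_h-\frac12L$ are $O(\|h\|+\e)$, as are the first derivatives of its leading
coefficients. For $\delta$ small and $\ell$ large, $d\Phi_h$ is therefore
strongly elliptic and
\begin{equation}\label{coercive}
\int\la d\Phi_h(v),v\ra\ge\tfrac c4\,\|v\|_{H^1}^2 .
\end{equation}
It is an isomorphism by the Lax--Milgram theorem and Schauder theory.

If $\Phi(h)=0$, then $h$ is smooth by elliptic regularity. The rest is the
argument of \cite{Bi}. Apply $b_{g+h}$ to the equation. By the Bianchi identity,
the $1$-form $\omega=b_g(h)$ satisfies $\nabla^*\nabla\omega=\Ric(\omega)$ in
the metric $g+h$. This metric has negative Ricci curvature, so $\omega=0$.
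\end{proof}

\section{A weighted Weitzenb\"ock formula}\label{weitz}

In this section we work on $(\H^n,g_0)$. Fix a point $o$, let $r$ be the
distance from $o$, and put $\nu=\nabla r$ and $a=\coth r$. Let $\m$ be the
bundle of trace-free symmetric tensors that annihilate $\nu$. We write
$$h=m+k,\qquad m\in\m,\quad k\in\m^\perp.$$
Note that $|k|^2\lesssim|\iota_\nu h|^2+(\tr h)^2$.

The starting point is the following inequality, proved by the method of Donnelly
and Xavier \cite{DX}. Its leading constant is the bottom of the spectrum of $L$
(see \cite{De}). The extra terms on the right are what we need, and they are the
reason for assuming $N\ge3$.

\begin{lemma}\label{sharp}
For symmetric tensors $v\in H^1(\H^n)$,
$$\int|\nabla v|^2-2\la\Rc v,v\ra\ge
\int\frac{N^2}4|v|^2+(N-2)|\iota_\nu v|^2+(\tr v)^2.$$
\end{lemma}

\begin{proof}
We may assume that $v$ is smooth with compact support not containing $o$. In an
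orthonormal frame,
$\la d^\nabla v,dr\wedge v\ra=\sum\nabla_iv_{jl}\,(\nu_iv_{jl}-\nu_jv_{il})$.
Put $q=(N-2)/2$. Integrating by parts with $\nabla\nu=a(g_0-dr^2)$ gives
$$\int\la d^\nabla v,dr\wedge v\ra-\la\dv v,\iota_\nu v\ra
=-\int a\,\bigl(q|v|^2+|\iota_\nu v|^2\bigr).$$
Now expand
$\int|d^\nabla v+q\,dr\wedge v|^2+|\dv v-q\,\iota_\nu v|^2\ge0$. Since $a\ge1$
and $|dr\wedge v|^2+|\iota_\nu v|^2=|v|^2$, we get
$$\int|d^\nabla v|^2+|\dv v|^2\ge\int q^2|v|^2+2q|\iota_\nu v|^2.$$
The curvature terms in (\ref{koiso}) equal $(N-1)|v|^2+(\tr v)^2$, and
$q^2+N-1=N^2/4$.
\end{proof}

We use weights of the form
$$\rho=\varphi\,e^{-N\max(r,2)}.$$
Here $\varphi$ is a positive Lipschitz function with $\varphi(o)=1$ and
$\varphi\le e^{-\kappa r}$ for some $\kappa>0$, and we assume that
\begin{equation}\label{admissible}
|\nabla\log\varphi|\lesssim1,\qquad\int\rho\,|\nabla\log\varphi|\lesssim1.
\end{equation}
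The number $\kappa$ makes the integrals below converge. No constant will depend
on it.

Let $h$ be a $C^2$ symmetric tensor with $|h|+|\nabla h|+|\nabla^2h|\le M$. Put
$$I=\int\rho\,\la Lh,h\ra,\qquad
W=\int\rho\,\bigl(|\partial_r\log\varphi|+|\nabla\log\varphi|^2\bigr)|h|^2.$$
By (\ref{admissible}), $W\lesssim M^2$.

\begin{lemma}\label{local}
We have $\int_{B(o,1)}|h|^2+\int\rho|k|^2\lesssim|I|+W$.
\end{lemma}

\begin{proof}
Let $\psi=\sqrt\rho$ and $v=\psi h$. Integration by parts gives
$$I=\int|\nabla v|^2-2\la\Rc v,v\ra-|\nabla\log\psi|^2|v|^2.$$
For $r>2$ we have
$|\nabla\log\psi|^2=\frac{N^2}4-\frac N2\partial_r\log\varphi
+\frac14|\nabla\log\varphi|^2$. For $r<2$ only the last of these terms is
present. Apply Lemma \ref{sharp}, and note that $\rho$ is bounded below on
$B(o,1)$.
\end{proof}

To measure how far $h$ is from an affine deformation, we change the connection.
Define skew endomorphisms $J_Y$ by $J_YY'=\la Y',\nu\ra Y-\la Y',Y\ra\nu$, acting
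on tensors as derivations, and put
$$D_Y=\nabla_Y-aJ_Y.$$
This is a metric connection with $D\nu=0$. It preserves $\m$ and $\m^\perp$, and
more generally every tensor that is invariant under the stabilizer $O(N)$ of
$\nu$.

The same definitions make sense when $o$ is a point at infinity, with $r$ a
Busemann function and $a=1$. In that case $D$ is flat. In the upper half-space
model with $o=\infty$ and height coordinate $x_n$, the $D$-parallel sections of
$\m$ are the tensors
\begin{equation}\label{affine}
x_n^{-2}\sum_{i,j\le N}m_{ij}\,dx_i\,dx_j,\qquad
(m_{ij})\hbox{ constant and trace-free}.
\end{equation}
These are the {\em affine deformations}. If $m$ is a small one, then $g_0+m$ is
hyperbolic and $b_{g_0}(m)=0$, so $\Phi_{g_0}(m)=0$.

Returning to a finite point $o$, we define the energy
$$Z=\int_{r>2}\rho\,|z|^2,\qquad z=(k,Dh).$$
Fix a cutoff function $\chi(r)$ equal to $0$ for $r\le2$ and to $1$ for
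$r\ge3$. For a vector field $Y$ we have $\dv Y=\tr DY+Na\la Y,\nu\ra$. When we
integrate by parts against $\chi\rho$, the last term cancels the derivative of
$e^{-Nr}$ up to $O(e^{-r})|Y|$. Since $\int\rho e^{-r}\lesssim1$, it follows
from (\ref{admissible}) that
\begin{equation}\label{parts}
\Bigl|\int\chi\rho\,\tr DY\Bigr|\lesssim\sup|Y|
\end{equation}
for every $Y$ that is bounded in $C^1$. In other words, at the critical rate of
decay a derivative contributes only a boundary term of bounded size.

\begin{lemma}\label{energy}
We have $Z\lesssim|I|+M^2$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_N$ be an orthonormal basis of $\nu^\perp$. Substituting
$\nabla=D+aJ$ gives, for $r\ge2$,
\begin{equation}\label{LD}
Lh=-\tr D^2h-ND_\nu h-2\sum_jJ_{e_j}D_{e_j}h+\mathcal Mh+O(Me^{-r}),
\end{equation}
where $\mathcal M=-\sum J_{e_j}^2-2\Rc$. The operator $\mathcal M$ vanishes on
$\m$. It equals $N+1$ on the symmetric products of $dr$ with covectors orthogonal
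to it, and $2N$ on the span of $g_0$ and $dr^2$. So it is positive definite on
$\m^\perp$.

Pair (\ref{LD}) with $h$, and work modulo terms $\tr DY$ with $|Y|\lesssim M^2$.
The first term gives $|Dh|^2$ and the second gives zero. Since $J_{e_j}$ maps
$\m$ into $\m^\perp$,
$$\sum\la J_{e_j}D_{e_j}h,h\ra
=\sum\la J_{e_j}D_{e_j}m,k\ra+\sum\la J_{e_j}D_{e_j}k,h\ra.$$
After moving the derivative off $k$ in the last sum, this is $O(|k||Dh|)$. The
region $r\le3$ contributes $O(M^2)$ to all the integrals. So (\ref{parts}) gives
$Z\lesssim|I|+\int\rho|k|^2+M^2$, and we apply Lemma \ref{local}.
\end{proof}

We now bring in the nonlinear equation. Put
$$f=\Phi_{g_0}(h),\qquad F=\int\rho|f|.$$
The nonlinear terms are pointwise $O(M^2)$, but this is of no use because
$\int\rho$ need not be bounded. The next lemma estimates them by the energy.

\begin{lemma}\label{null}
If $M$ is smaller than a constant depending only on $n$, then
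$$|I|\lesssim MZ+M^3+MF.$$
\end{lemma}

\begin{proof}
Write $2f=Lh+Q$. We must estimate $\int\rho\la Q,h\ra$. The region $r\le3$
contributes $O(M^3)$, so we may insert the factor $\chi$.

The tensor $\Phi_{g_0}(h)$ is a smooth $O(n)$-equivariant function of
$(h,\nabla h,\nabla^2h)$. It is affine in $\nabla^2h$, with coefficients
depending only on $h$. Substitute $\nabla=D+aJ$, and then replace $a$ by $1$ and
$a'$ by $0$. For $r\ge2$ we obtain
\begin{align}
2f&=A(h)D^2h+B(h,Dh)+O(Me^{-r}),\label{full}\\
Q&=(A(h)-A(0))D^2h+B_1(h,Dh)+O(M^2e^{-r}).\label{quad}
\end{align}
Here $A$ and $B$ are fixed smooth $O(N)$-equivariant functions, and $B_1$ is $B$
minus its linear part at the origin. When $o$ is at infinity the same formulas
hold with no error term. Applying them to affine deformations shows that
\begin{equation}\label{vanish}
B(m,0)=B_1(m,0)=0\qquad\hbox{for all small }m\in\m.
\end{equation}

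Call a function $G$ {\em negligible} if
$|\int\chi\rho\,G|\lesssim MZ+M^3+MF$. Functions of size $O(M|z|^2)$,
$O(M^3e^{-r})$ or $O(M|f|)$ are negligible. So are the following three kinds of
$O(N)$-invariant expression, in which $P$ denotes a fixed smooth function, with
values in linear forms, that vanishes to second order at $0$.
\begin{itemize}
\item[(a)] $P(h)D^2h$. This equals $\tr DY+O(M|Dh|^2)$ with $|Y|\lesssim M^3$,
and (\ref{parts}) applies.
\item[(b)] $P(h)Dk$. This equals $\tr DY+O(M|Dh||k|)$ with $|Y|\lesssim M^3$.
\item[(c)] $P(m)D^\perp m$, where $D^\perp$ is the derivative in directions
orthogonal to $\nu$. This is identically zero, because $-{\rm Id}\in O(N)$ fixes
$m$ and changes the sign of $D^\perp m$.
\end{itemize}

Pair (\ref{quad}) with $h$. The first term is of type (a). By (\ref{vanish}) and
Taylor expansion about $(m,0)$,
$$\la B_1(h,Dh),h\ra=P(m)z+O(M|z|^2)$$
for some $P$ as above. The components of $z$ are $Dk$, $D^\perp m$ and
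$z_0=(D_\nu m,k)$. The first two give terms of types (b) and (c). It remains to
treat an invariant expression $P(m)z_0$.

For this we use the equation. Expanding (\ref{full}) about $(m,0)$ and using
(\ref{vanish}), we get
$$K(m)z_0=2f-A(h)D^2h-K_1(m)Dk-K_2(m)D^\perp m+O(|z|^2+Me^{-r}),$$
where $K$, $K_1$, $K_2$ are smooth and equivariant. By (\ref{LD}),
$K(0)z_0=-ND_\nu m+\mathcal Mk$. Thus $K(0)$ is an isomorphism from
$\m\oplus\m^\perp$ to the symmetric tensors, and so is $K(m)$ for small $m$.
Apply $P(m)K(m)^{-1}$ to the displayed equation. The terms on the right become,
in order, $O(M^2|f|)$, terms of types (a), (b) and (c), and
$O(M^2|z|^2+M^3e^{-r})$. All are negligible.
\end{proof}

For small $M$, Lemmas \ref{energy} and \ref{null} give $Z\lesssim M^2+MF$, and
then $|I|\lesssim M^3+MF$. Together with Lemma \ref{local}, this proves the
inequality we have been aiming at.

\begin{theorem}\label{key}
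Let $\rho$ be a weight as above, and let $M$ be smaller than a constant depending
only on $n$. Then
$$Z\lesssim M^2+MF\qquad\hbox{and}\qquad
\int_{B(o,1)}|h|^2\lesssim M^3+MF+W.$$
\end{theorem}

\section{A packing argument for horoballs}\label{pack}

To use Theorem \ref{key} we need a weight for which both $F$ and $W$ are small.
The first requirement asks that $\varphi$ decay, and the second that it decay
only where $h$ is controlled by the energy.

Identify the universal cover of $X$ with $\H^n$. The cusp neighborhoods lift to
disjoint horoballs. Let $H_j$ be those that do not contain $o$, and let $p_j$ be
the point of $H_j$ closest to $o$. Each $H_j$ contains a unit ball whose boundary
passes through $p_j$. These balls are disjoint, so the number of points $p_j$ in
a ball of radius $R$ is bounded in terms of $R$ and $n$.

Fix a smooth function $b:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to
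$0$ on $[1,\infty)$. Put
$$\sigma(x)=\sum_jb\bigl(d(x,p_j)\bigr),\qquad S(x)=\int_{[o,x]}\sigma,$$
the integral being along the geodesic from $o$ to $x$. For
$\eta,\kappa\in(0,1]$ we take
$$\varphi=e^{-\eta S-\kappa r}.$$

\begin{lemma}\label{weight}
We have $|\nabla S|\lesssim1$, and
$$\sum_j\rho(p_j)\lesssim\frac1\eta,\qquad
\int\rho|\nabla S|\lesssim\frac1\eta,\qquad\kappa\int\rho\lesssim1.$$
In particular (\ref{admissible}) holds. Moreover, for fixed $X$, $o$ and $\eta$,
we have $\kappa\int\rho\to0$ as $\kappa\to0$.
\end{lemma}

\begin{proof}
The functions $\sigma$ and $|\nabla\sigma|$ are bounded. Use polar coordinates
$(r,\omega)$ about $o$. Since $\sinh s/\sinh r\le e^{s-r}$ for $s\le r$,
\begin{equation}\label{gradS}
|\nabla S|(r,\omega)\le\sigma(r,\omega)
+\int_0^re^{s-r}|\nabla\sigma|(s,\omega)\,ds\lesssim1.
\end{equation}
Hence $\rho$ varies by a bounded factor on any unit ball.

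The measure $\rho\,d\!\vol$ is at most a constant times $\varphi\,dr\,d\omega$,
and the two are comparable for $r\ge1$. Along each ray,
$\int\varphi\sigma\,dr\le\int e^{-\eta S}dS\le1/\eta$. Therefore
$$\sum_j\rho(p_j)\lesssim\int\rho\sigma\lesssim1/\eta.$$
As $\varphi$ decreases along rays, (\ref{gradS}) and Fubini's theorem give
$$\int\rho|\nabla S|\lesssim\iint\varphi\,(\sigma+|\nabla\sigma|)\,dr\,d\omega
\lesssim1+\sum_j\rho(p_j)\lesssim1/\eta.$$

Finally,
$\kappa\int\rho\lesssim\iint\kappa e^{-\kappa r}e^{-\eta S}\,dr\,d\omega
\lesssim1$. A ray from $o$ that reaches a sufficiently large fixed depth in $H_j$
enters $H_j$ within distance $1/4$ of $p_j$. By ergodicity of the geodesic flow
of $X$, almost every ray does this for infinitely many $j$. So $S\to\infty$ along
almost every ray, and the last claim follows by dominated convergence.
\end{proof}

Next we show that the weight of a whole horoball is governed by $\rho(p_j)$.
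Let $H$ be a horoball covering the $i$th cusp. The coordinate $u$ lifts to $H$
and extends to $\H^n$ as the exponential of a Busemann function.

\begin{lemma}\label{horoball}
Let $G\ge0$ be a function of $u$. If $H=H_j$, then
$$\int_H\rho\,G\lesssim\rho(p_j)\int_0^{U_i}G(u)\,(u/U_i)^N\,\frac{du}u.$$
If $H$ contains $o$ and $u_0=u(o)$, then
$$\int_H\rho\,G\lesssim\int_0^{U_i}G(u)\,\min\bigl(1,(u/u_0)^N\bigr)\,\frac{du}u.$$
\end{lemma}

\begin{proof}
Use the upper half-space model with $H=\{x_n\ge1\}$ and $o=(0,s)$, so that
$u=U_i/x_n$. At the point $(x,x_n)$ we have
$e^{-r}\le2sx_n/(|x|^2+x_n^2+s^2)$. The integral of $e^{-Nr}$ over the horosphere
of height $x_n$ is therefore $O(\min(1,(s/x_n)^N))$. Since
$\rho\lesssim e^{-Nr}$, this gives the second claim.

If $H=H_j$, then $p_j=(0,1)$ and $s=e^{-r(p_j)}$. A ray from $o$ that meets $H$
enters it at a point with $|x|\le1$. As $|\nabla S|\lesssim1$ and $\varphi$
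decreases along rays, $\varphi\lesssim\varphi(p_j)$ throughout $H$. This gives
the first claim.
\end{proof}

So far the systole of the cusps has played no role. It enters in the following
lemma.

\begin{lemma}\label{sink}
If $h$ is lifted from $X$, then $\int\rho\,\sigma|h|^2\lesssim Z+M^2$.
\end{lemma}

\begin{proof}
Let $B_j=B(p_j,1)$. We claim that there is $r_0=r_0(n)\ge3$ such that
\begin{equation}\label{poincare}
\int_{B_j}|h|^2\lesssim\int_{B_j}|z|^2\qquad\hbox{whenever }r(p_j)\ge r_0.
\end{equation}
The lemma follows on multiplying by $\rho(p_j)$ and summing, because only
boundedly many $p_j$ have $r(p_j)<r_0$.

Normalize so that $H_j=\{x_n\ge1\}$, $p_j=(0,1)$, and the shortest element
$\tau$ of the cusp group is translation by $(\mu,0,\dots,0)$. The ball
$B=B_j$ and the isometry $\tau$ are now fixed, $B\cap\tau B\neq\emptyset$, and
$o=(0,e^{-r(p_j)})$.

If the claim fails, there is a sequence of base points tending to the ideal point
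$0$, and of $\tau$-invariant tensors, with $\int_B|h|^2=1$ and
$\int_B|z|^2\to0$. These tensors are bounded in $H^1(B)$. A subsequence converges
in $L^2(B)$ to a nonzero tensor $h_\infty$, which satisfies $k=0$ and
$Dh_\infty=0$ with respect to the ideal point $0$. So $h_\infty$ is an affine
deformation. It also agrees with $\tau_*h_\infty$ on $B\cap\tau B$.

Change coordinates so that the ideal point $0$ goes to $\infty$. Then $h_\infty$
has the form (\ref{affine}), and the ideal point $\tau(0)$ goes to some
$x'\in\R^N$. On $B\cap\tau B$ the tensor $h_\infty$ annihilates the unit vector
field pointing away from $x'$. The horizontal part of that field at $(x,x_n)$ is
a positive multiple of $x-x'$. Hence the matrix $(m_{ij})$ annihilates an open
set of vectors, and $h_\infty=0$. This contradiction proves (\ref{poincare}).
\end{proof}

\begin{corollary}\label{keyX}
Let $h$ be lifted from $X$, and let $M$ be smaller than a constant depending only
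on $n$. Then for every $o$ and every $\eta\in(0,1]$,
$$\int_{B(o,1)}|h|^2\lesssim(\eta+M)M^2+M\sup_{\kappa}F.$$
\end{corollary}

\begin{proof}
We have $\partial_r\log\varphi=-\eta\sigma-\kappa$ and
$|\nabla\log\varphi|^2\lesssim\eta^2|\nabla S|+\kappa$. By Lemmas \ref{weight}
and \ref{sink},
$$W\lesssim\eta(Z+M^2)+\eta M^2+M^2\kappa\int\rho.$$
Insert this in Theorem \ref{key}, use $Z\lesssim M^2+MF$, and let $\kappa\to0$.
\end{proof}

\section{Controlling the correction term}\label{control}

We now return to $X(\gamma)$. Suppose that $\Phi(h)=(1-t)\Phi(0)$ for some
$t\in[0,1]$, that $M=\|h\|$ is small and nonzero, and that $\ell$ is large.

Multiply $h$ by a fixed cutoff function of $u$, equal to $0$ for $u\le2$ and to
$1$ for $u\ge3$. The result extends by zero to a tensor $\tilde h$ on the cusped
manifold $X$. Its $C^2$ norm with respect to $g_0$ is $O(M)$. We denote its lift
to $\H^n$ by the same symbol.

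\begin{lemma}\label{pointwise}
Let $o\in\H^n$ be a point that lies either outside the horoballs or in a horoball
with $u_0=u(o)\ge10$. For every $\eta\in(0,1]$,
$$\frac1{M^2}\int_{B(o,1)}|\tilde h|^2\lesssim
\eta+M+\frac1\eta\Bigl(\frac\e M+\e\log\ell\Bigr)+u_0^{-N}\log u_0,$$
where the last term is omitted if $o$ lies outside the horoballs.
\end{lemma}

\begin{proof}
Let $f=\Phi_{g_0}(\tilde h)$. It vanishes outside the cusps, where $g=g_0$ and
$\Phi(0)=0$. It also vanishes where $u\le2$, and it is $O(M)$ where $2\le u\le3$.
Where $3\le u\le U_i$, the difference between $\Phi_g(h)-\Phi_g(0)$ and
$\Phi_{g_0}(h)$ is a smooth function of the $2$-jets of $h$ and $g-g_0$, and it
vanishes when either jet is zero. So this difference is $O(Mu^{-N})$. Since
$\Phi_g(h)-\Phi_g(0)=-t\Phi(0)$, we conclude that in the $i$th cusp
$$|f|\lesssim\e\,{\bf 1}_{\{U_i/2\le u\le U_i\}}
+Mu^{-N}\,{\bf 1}_{\{2\le u\le U_i\}}.$$

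By Lemma \ref{horoball}, a horoball $H_j$ covering the $i$th cusp contributes
$$O\bigl(\rho(p_j)(\e+MU_i^{-N}\log U_i)\bigr)$$
to $F$, and $U_i^{-N}\log U_i\lesssim\e\log\ell$. The horoball containing $o$, if
there is one, contributes $O(\e+Mu_0^{-N}\log u_0)$. Summing with Lemma
\ref{weight}, we find that for all $\kappa$
$$F\lesssim\frac1\eta\,(\e+M\e\log\ell)+Mu_0^{-N}\log u_0.$$
Now apply Corollary \ref{keyX}.
\end{proof}

The lemma says that a correction term much larger than $\e$ would have to
concentrate near the cores of the tubes. There it is ruled out by the rigidity of
the black hole.

\begin{proof}[Proof of Theorem \ref{apriori}]
If the theorem is false, there is a sequence of manifolds, slopes and solutions
$h$ along which
$$\ell\to\infty,\qquad M=\|h\|\to0,\qquad\e/M\to0.$$
The equation shows that $Lh$ has $C^{0,1/2}$ norm $O(\e+M^2)$. By the Schauder
estimates, $M\lesssim\sup|h|+\e+M^2$. So there are points $x$, one for each term
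of the sequence, at which $|h(x)|\ge cM$ with $c>0$ fixed.

Suppose that, along a subsequence, the points $x$ lie outside the tubes or
$u(x)\to\infty$. Take $o$ to be a lift of $x$. Since $|\nabla\tilde h|\lesssim M$,
the left side of the inequality in Lemma \ref{pointwise} is bounded below by a
positive constant. The upper limit of the right side is $\eta$, which is
arbitrary. This is impossible. Hence the points $x$ lie in tubes, with $u(x)$
bounded.

Lift $h/M$ to the universal cover $\{u\le U_i\}\subset\B$ of the tube containing
$x$, and translate in $y$ so that the lifts of $x$ remain bounded. These regions
exhaust $\B$. A subsequence of the tensors $h/M$ converges in $C^2$ on compact
sets to a bounded, nonzero solution $h_\infty$ of $Lh_\infty=0$.

Fix a point of $\B$ with $u_0\ge10$, and apply Lemma \ref{pointwise} at the
corresponding points of the cusps. Pass to the limit along the sequence, and then
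let $\eta\to0$. The integral of $|h_\infty|^2$ over a ball of fixed radius about
the chosen point is then $O(u_0^{-N}\log u_0)$. By interior estimates,
$|h_\infty|^2\lesssim u^{-N}\log(2u)$ on all of $\B$. Corollary \ref{liouville}
gives $h_\infty=0$, a contradiction.
\end{proof}

This completes the proofs of Theorem \ref{main} and Corollary \ref{count}.

\begin{remark*}
Outside the tubes $g=g_0$. So Theorem \ref{main} also says that the complement of
the cusp neighborhoods in $X$ embeds in $(X(\gamma),g_E)$ with bilipschitz
constant $1+O(\ell^{1-n})$, and that the sectional curvatures of $g_E$ are
$-1+O(\ell^{1-n})$ there.
\end{remark*}

\section{Volume comparison}\label{compare}

Neumann and Zagier \cite{NZ} showed that a long Dehn filling of a fixed
hyperbolic $3$-manifold reduces the volume by approximately
$\pi^2\sum\hat L_i^{-2}$, and \cite{HK1} gives bounds on the volume change that
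are independent of the manifold. The decrease of volume in higher dimensions is
discussed in \cite{An}. Our estimates give its leading term with a uniform
relative error, even when the total decrease is large.

\begin{theorem}\label{volume}
For the Einstein metric $g_E$ of Theorem \ref{main},
$$\vol(X)-\vol(X(\gamma),g_E)=
\bigl(1+O(\ell^{-N})\bigr)\,\frac1{2N}\Bigl(\frac{4\pi}N\Bigr)^N
\sum_i\hat L_i^{-N},\qquad N=n-1.$$
\end{theorem}

\begin{proof}
Let $v_i=\vol(\R^N/\Lambda_i)=\beta^N\hat L_i^{-N}$. The volume form in a tube is
$u^{N-1}du\,d\theta\,dy$, whatever the function $V$. Hence
$\vol(g)=\vol(X)-\sum v_i/N$. The scalar curvature in the $i$th tube is
$${\rm scal}_g=-u^{1-N}(u^{N-1}V)''=-N(N+1)+u^{1-N}\bigl(u\,\xi(u/U_i)\bigr)'',$$
so the integral of ${\rm scal}_g+N(N+1)$ over that tube is $-v_i$.

The Einstein--Hilbert functional
$\mathcal E(g)=\int\bigl({\rm scal}_g+N(N-1)\bigr)\,d\!\vol_g$ therefore takes the
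values
$$\mathcal E(g)=-2N\vol(X)+\sum v_i,\qquad\mathcal E(g_E)=-2N\vol(g_E).$$
The metric $g_E=g+h$ is a critical point of $\mathcal E$. The curvature is bounded
along the segment from $g$ to $g_E$, so after an integration by parts the second
derivative of $\mathcal E$ along this segment is $O(\|h\|_{H^1}^2)$. Thus
$\mathcal E(g)-\mathcal E(g_E)=O(\|h\|_{H^1}^2)$.

Integrating (\ref{coercive}) along the same segment gives
$\|h\|_{H^1}^2\lesssim-\int\la\Phi(0),h\ra$. The $i$th shell has volume
$O(v_iU_i^N)$, and $|\Phi(0)|\lesssim U_i^{-N}$ on it. Hence
$$\|h\|_{H^1}^2\lesssim\int|\Phi(0)|^2\lesssim\sum v_iU_i^{-N}
\lesssim\e\sum v_i.$$
It follows that $2N\bigl(\vol(X)-\vol(g_E)\bigr)=(1+O(\e))\sum v_i$.
\end{proof}

\begin{remark*}
Setting $N=2$ in the formula gives the Neumann--Zagier coefficient $\pi^2$,
although our proof does not cover that dimension.
\end{remark*}

\end{document}
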